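\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm0}{Theorem}[section]
\newtheorem{prop}{Proposition}[subsection]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator{\val}{val}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P^1}
\newcommand{\GG}{\mathbb G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\gp}{\mathfrak p}
\newcommand{\gm}{\mathfrak m}
\newcommand{\rb}{\overline\rho}
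\newcommand{\gF}{\Gal(\overline\Q/F)}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Div}{\mathrm{Div}^1}
\newcommand{\cu}{\mathrm{c}}

\title[Hilbert modular forms and Galois extensions]{Hilbert modular forms modulo $p$ and Galois extensions at finite level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be a totally real field, $v$ a place above $p$ of ramification index $e$, and $\rb$ an absolutely irreducible mod $p$ Galois representation occurring in the cohomology of a tower of Shimura curves. We recover the restriction of $\rb$ at $v$ from a finite-dimensional piece of the associated representation of $\GL_2(F_v)$, its diagram of level $\lfloor pe/(p-1)\rfloor+1$. The field $F_v$ is arbitrary and no genericity is assumed. (One degenerate case, which the Taylor--Wiles hypothesis excludes, uses about twice this level.) For $p$ odd, this level is optimal when $F_v$ is unramified, and any general bound must grow linearly with $e$.
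\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Let $F$ be a totally real field, $v$ a place of $F$ above $p$ and $L=F_v$. A modular representation $\rb$ of $\gF$ in characteristic $p$ cuts out an admissible smooth representation $\pi$ of $\GL_2(L)$ in the \'etale cohomology of a tower of Shimura curves. One expects $\pi$ to encode the restriction $\rb_v$ of $\rb$ to $\Gal(\overline L/L)$. For modular curves this is part of Emerton's theorem \cite{Em}. When $L\ne\Q_p$, explicit information on $\pi$ mostly comes from a finite-dimensional piece of it, its diagram in the sense of \cite{BP}.

Breuil and Diamond \cite{BD} treated the case where $L$ is unramified and $\rb_v$ is reducible and generic (which forces $p\ge5$), under a Taylor--Wiles hypothesis and conditions at the other places. They attached scalars $x(J)$ to the diagram, computed them from the Fontaine--Laffaille module of $\rb_v$, and deduced that they determine the extension class of $\rb_v$. More such scalars were computed by Hu \cite{Hu} and Wang \cite{YW}. Dotto and Le \cite{DL} showed that the whole diagram depends only on $\rb_v$, and \cite{BHHMS} relates $\pi$ to multivariable $(\varphi,\cO_L^\times)$-modules. All these results assume that $L$ is unramified and $\rb_v$ generic. For arbitrary $L$, Scholze \cite{Sc1} proved, for totally definite quaternion algebras, that the entire representation $\pi$ determines $\rb_v$, but without a bound on the part of $\pi$ that is needed. See \cite{BHHKMSS} for a recent account.

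We ask whether a diagram still determines $\rb_v$ when $L$ is ramified or $\rb_v$ is not generic. The usual diagram does not. We show that it is enough to raise its level to an explicit value, which depends only on $p$ and on the ramification index $e$ of $L$.

Here are the precise statements. Let $\gp=(\varpi)$ be the maximal ideal of $\cO_L$ and $q=|\cO_L/\gp|$. Put
$$G=\GL_2(L),\quad K=\GL_2(\cO_L),\quad K_j=1+\gp^j{\rm M}_2(\cO_L),\quad \Pi=\begin{pmatrix}0&1\\ \varpi&0\end{pmatrix}.$$
The \emph{diagram of level $j$} of a smooth representation $\pi$ of $G$, written $D_j(\pi)$, consists of the $KL^\times$-representation $\pi^{K_j}$ and of the action of $\Pi$ on $\pi^{K_j}\cap\Pi\pi^{K_j}$. For $j=1$ this intersection is the space of pro-$p$ Iwahori invariants, so $D_1(\pi)$ is the usual diagram. In the whole paper we set
$$r=\frac{pe}{p-1},\qquad n=\lfloor r\rfloor+1 .$$

Our substitute for the $x(J)$ comes from the first Drinfeld covering of the $p$-adic upper half plane. Let $Y$ be its part above the vertex of the tree fixed by $K$, and $Y'\supset Y\sqcup\Pi Y$ its part above the closed edge stabilised by $\Pi$. Each connected component of $Y$ is the affinoid $\{y^{q+1}=z^q-z,\ |y|=1\}$, on which the group $\mu$ of $(q+1)$-th roots of unity acts through $y$. For a $\Z_p[\mu]$-module $N$, let $N^\cu$ be the kernel of $\sum_{\zeta\in\mu}[\zeta]$, that is, the canonical complement of $N^\mu$. Define
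$$V(\pi)=\big\{\xi\in H^1(Y,\pi(1))^\cu\ \text{fixed by $KL^\times$ and such that $(\xi,\Pi\xi)$ extends to $Y'$}\big\}.$$
This is a representation of the Weil group $W_L$.

\begin{thm0}\label{T1}
For every smooth mod $p$ representation $\pi$ of $G$, the $W_L$-representation $V(\pi)$ depends only on the diagram $D_n(\pi)$.
\end{thm0}

On a component $Z$ of $Y$ one has $H^1(Z,\mu_p)=\cO(Z)^\times/p$ (see \cite{Ta}; we do not use this). So $\xi$ is a finite sum $\sum u_i\otimes w_i$ with $u_i$ units and $w_i\in\pi$. The gluing condition is a system of linear relations between the $w_i$ and the $\Pi w_i$, like the relation which defines $x(J)$.

Now let $\pi\neq0$ be attached to an absolutely irreducible $\rb$ and to a tower of compact Shimura curves split at $v$, with a sufficiently small level away from $v$ (\S\ref{gprel}). Call $\pi$ \emph{of Steinberg type} if every irreducible $K$-subrepresentation of $\pi$ has dimension $q$. Call $(\pi,\rb_v)$ \emph{degenerate} if $\pi$ is of Steinberg type and $\rb_v$ is scalar. This never happens if $L$ has no primitive $p$-th root of unity, or if $\rb$ satisfies the Taylor--Wiles hypothesis of \cite{BD} (Lemma \ref{nondeg}).

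Let $\St$ be the space of locally constant functions on $\PP(L)$ modulo constants. For a homomorphism $\tau$ from $L^\times$ to the coefficient field $k_E$, define $f_\tau$ on $L^2\setminus\{0\}$ by $f_\tau(a,b)=\tau(a)$ if $|a|>|b|$ and $f_\tau(a,b)=\tau(b)$ otherwise. For $g\in G$, the function $gf_\tau-f_\tau$ descends to $\PP(L)$.

\begin{thm0}\label{T2}
(i) The space $V(\pi)$ has finite dimension $d$, and
$$V(\pi)^{\oplus2}\cong\rb_v^{\,\oplus d}.$$
If $\pi$ is not of Steinberg type, then $d>0$.

(ii) Suppose that $\pi$ is of Steinberg type and $\rb_v$ is not scalar. After twisting $\pi$ and $\rb_v$ by corresponding characters, there is a nonzero map $\phi:\St\to\pi$, and $\rb_v$ is an extension of $1$ by $\omega$ whose class $c\in L^\times\otimes k_E$ satisfies $\val(c)\ne0$. For any such $\phi$, the system
\begin{equation}\label{system}
gw-w=\phi(gf_\tau-f_\tau),\qquad g\in KL^\times\cup\{\Pi\},
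\end{equation}
has a solution $w\in\pi^{K_n}$ if and only if $\tau(c)=0$.
\end{thm0}

These two theorems give the main result.

\begin{thm0}\label{T3}
Let $(\pi,\rb_v)$ and $(\pi',\rb'_{v'})$ come from two sets of global data with identifications $F_v\cong L\cong F'_{v'}$, and let $a,a'\ge1$. If neither pair is degenerate and $D_n(\pi)^{\oplus a}\cong D_n(\pi')^{\oplus a'}$, then $\rb_v\cong\rb'_{v'}$. With $2n+1$ in place of $n$, the same holds for all pairs.
\end{thm0}

Thus $L$ and $p$ are arbitrary, $\rb_v$ may be irreducible or non-generic, and no multiplicity one statement is needed. The level is independent of the residue degree. It equals $e+1$ when $e<p-1$, and it equals $2$ when $L$ is unramified and $p$ is odd. It cannot be replaced by a constant.

\begin{thm0}\label{T4}
Let $p$ be odd. Even for $\rb,\rb'$ satisfying the Taylor--Wiles hypothesis, Theorem \ref{T3} becomes false if $n$ is replaced
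\begin{enumerate}
\item[(i)] by $n-1=1$, for any unramified $L$;
\item[(ii)] by $(n-1)/p=e/(p-1)$, for certain fields $L$ with $e$ arbitrarily large.
\end{enumerate}
\end{thm0}

We do not determine the exact optimal level for ramified $L$. Nor do we reprove the closed formula of \cite{BD}, which in the unramified generic case uses only level $1$.

We briefly describe the proofs. The heart of Theorem \ref{T1} is that a $\Z/p$-covering of a disc splits once the radius is multiplied by less than $|p|^{p/(p-1)}$. Hence $K_n$ acts trivially on $H^1(Y,\F_p)$. The space $V(\pi)$ is essentially a depth zero part of Scholze's functor. The link between that functor and the mod $p$ cohomology of the Drinfeld tower, and the smoothness of the dual of this cohomology over a finite extension of $L$, are due to Colmez, Dospinescu and Nizio\l\ \cite{CDN}. For $L=\Q_p$ the first covering was studied by Pan \cite{Pa}.

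For Shimura curves split at $v$, the uniformisation used in \cite{Sc1} is not available. We replace it by the Igusa stack of \cite{DHKZ} and by the fact, basic in geometric Langlands theory and in \cite{FS}, that modifications of a bundle at two distinct points commute. Non-vanishing comes from supersingular curves of self-intersection $-2$, in the spirit of \cite{XZ}. Theorem \ref{T2}(ii) is a mod $p$ analogue of the descriptions of $\mathcal L$-invariants by Breuil \cite{Br} and Ding \cite{Di}.

Section \ref{local} contains the local results. After preliminaries (\S\ref{lprel}), we study congruence subgroups acting on torsors (\S\ref{tors}), prove Theorem \ref{T1} (\S\ref{diag}) and treat $\St$ (\S\ref{stein}). Section \ref{global} is global. We recall the geometry (\S\ref{gprel}), compute the Galois action (\S\ref{exch}), prove non-vanishing (\S\ref{cyc}), and deduce Theorems \ref{T2} and \ref{T3} (\S\ref{main}) and Theorem \ref{T4} (\S\ref{lower}).

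We end with some notation. The coefficient field $k_E$ is the residue field of a sufficiently large finite extension $E$ of $\Q_p$. We write $\varepsilon$ for the cyclotomic character and $\omega$ for its reduction, $I\subset K$ for the upper Iwahori subgroup, and $C$ for the completion of $\overline L$. Cohomology of v-stacks is v-cohomology. For \'etale sheaves on spatial diamonds it agrees with \'etale cohomology and turns cofiltered limits into colimits \cite[\S14]{Sc2}.

\section{Local results}\label{local}

\subsection{Some preliminaries}\label{lprel}

We collect the facts on the Lubin--Tate and Drinfeld towers that will be used.

Let $\Delta$ be the quaternion division algebra over $L$, let $\Delta_m=1+\gp_\Delta^m$, and let $\Delta^1$ be the kernel of the reduced norm. We view $\mu$ inside $\Delta^1$. The functor $N\mapsto N^\cu$ is exact.

Let $\Div=[\Spd C/W_L]$ be the space, over $\overline\F_q$, of degree one divisors on the Fargues--Fontaine curve of $L$ \cite[Ch.~II]{FS}. We write $\cE\subset_x\cE'$ for an injection of vector bundles whose cokernel is a line bundle on the divisor $x$. Let $\cM_x$ be the space of injections $\cO^2\subset_x\cO(1/2)$, and $\cM$ its fibre over $\Spd C$. It carries commuting actions of $G$, $\Delta^\times$ and $W_L$. Let $\Omega$ be the Drinfeld upper half plane over $C$. We use three standard facts.

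\begin{enumerate}
\item[(a)] The image and the kernel of the map on fibres at $x$ define a $G$-torsor $\cM\to\PP$ and a $\Delta^\times$-torsor $\cM\to\Omega$ \cite{SW}. By construction, $\cO_\Omega(1)$ and $\cO_{\PP}(-1)$ have $G$-equivariantly isomorphic pullbacks to $\cM$.
\item[(b)] The determinant maps $\cM$ onto an $L^\times$-torsor, with connected fibres \cite{St}. On this torsor the three groups act, up to sign, through the determinant, the reduced norm and the reciprocity map.
\end{enumerate}
Fix a fibre $\cM^0$. It is an $\SL_2(L)$-torsor over $\PP$ and a $\Delta^1$-torsor over $\Omega$. For $m\in\{1,2\}$ put $\Delta_m^1=\Delta_m\cap\Delta^1$, $\cM_m=\cM/\Delta_m$ and $\Sigma_m=\cM^0/\Delta^1_m$. Then $\Sigma_m$ is a connected component of the rigid curve $\cM_m$, with stabiliser $G^1=\det^{-1}(1+\gp)$. The covering $\Sigma_1\to\Omega$ has group $\mu$, and $\Sigma_2\to\Sigma_1$ has group $\Delta_1/\Delta_2\cong\F_{q^2}$.
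\begin{enumerate}
\item[(c)] Above a vertex of the tree, $\Sigma_1$ is the connected affinoid of the introduction. Above an open edge it is an open annulus \cite{Te}, \cite{HW}.
\end{enumerate}
Let $Y_m\subset Y'_m$ be the parts of $\cM_m$ above the standard vertex and the standard closed edge, so that $Y=Y_1$ and $Y'=Y'_1$. A \emph{piece} of one of these spaces is its intersection with a connected component of $\cM_m$. Pieces are affinoid.

By (a), a smooth representation $\pi$ of $G$ defines a $\Delta^\times$-equivariant \'etale sheaf $\cF_\pi$ on $\PP$.

\begin{thm}[{\cite[Thm.~3.2]{Sc1}}]\label{scholze}
If $\pi$ is an admissible mod $p$ representation, the $\Delta^\times$-representations $H^i(\PP_C,\cF_\pi)$ are admissible, and they do not change when $C$ is replaced by a complete algebraically closed extension $C'$.
\end{thm}

As $\cF_\pi$ is overconvergent, one may also take any $\Spa(C',C'^+)$ as the base \cite[\S8.2]{Hub}. We put
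$$\cH_m(\pi)=H^1([\PP/\Delta_m],\cF_\pi(1))=H^1([\cM_m/G],\pi(1)),\qquad V_m(\pi)=\cH_m(\pi)^\cu .$$
Both stacks are $[\cM/(G\times\Delta_m)]$. If $\pi$ is admissible, $\cH_m(\pi)$ has finite dimension, by Theorem \ref{scholze} and the Hochschild--Serre spectral sequence.

\subsection{Congruence subgroups and torsors}\label{tors}

We show that $K_n$ acts trivially on the mod $p$ cohomology of $Y$, and that a class on $Y'$ is determined at the two vertices.

The binomial series $(1+X)^{1/p}$ converges for $|X|<|\varpi|^r$, and then $|(1+X)^{1/p}-1|\le|X/p|$. Hence $1+\gp^n\subset L^{\times p}$, and every element of $K_{2n+1}$ is the $p$-th power of an element of $K_{n+1}$. Radii below lie in $|C^\times|$.

\begin{lem}\label{disc}
Let $Z$ be a rigid space over $C$, let $\mathbb B_s$ be a closed polydisc of radius $s$, and let $\cT$ be a torsor on $\mathbb B_s\times Z$ under a finite abelian group $A$. Assume either that $p\nmid|A|$ and $s'=s$, or that $pA=0$ and $s'<s|\varpi|^r$. Then every section of $\cT$ over $0\times Z$ extends uniquely to $\mathbb B_{s'}\times Z$.
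\end{lem}

\begin{proof}
We may take $A=\mu_N$ with $p\nmid N$ or $N=p$. Let $b:\mathbb B_{s'}\times Z\to Z$ be the projection. We must show that $b_*\cT\to\cT|_{0\times Z}$ is an isomorphism. Since $b$ is quasi-compact and separated, the stalks of $b_*\cT$ are computed on geometric fibres \cite[\S2.6]{Hub}. So we may replace $Z$ by a geometric point.

A Tate algebra is factorial, so $\cT$ is the torsor of $N$-th roots of a unit $u$, and we may assume $u(0)=1$. Then $|u-1|<1$ on $\mathbb B_s$, hence $|u-1|<s'/s$ on $\mathbb B_{s'}$. The binomial series gives an $N$-th root of $u$ on $\mathbb B_{s'}$. Thus $\cT$ is trivial on this connected space.
\end{proof}

For $s<1$, let $\GG_s$ be the rigid analytic group of $2\times2$ matrices $1+X$ with $|X|\le s$. It is a polydisc. Suppose that it acts on $Z$, and let $Z'\to Z$ be an $A$-torsor. Apply Lemma \ref{disc} to the torsor of isomorphisms between the pullbacks of $Z'$ by the action and by the projection. We obtain:
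\begin{equation}\label{lift}
\text{the action of $\GG_{s'}$ lifts uniquely to an action on $Z'$ commuting with $A$.}
\end{equation}
Associativity follows from uniqueness over $\GG_{s'}\times\GG_{s'}$. In particular $\GG_{s'}(C)$ acts trivially on $H^1(Z,A)$.

\begin{prop}\label{trivial}
(i) The group $K_n$ acts trivially on $H^1(Z,\F_p)$ for each piece $Z$ of $Y_1$.

(ii) The group $K_{2n+1}$ acts trivially on $H^1(Z,\F_p)$ for each piece $Z$ of $Y'_2$.
\end{prop}

\begin{proof}
These groups lie in $G^1$, so they stabilise each piece.

(i) For every $s<1$, the group $\GG_s$ preserves the vertex affinoid of $\Omega$, which is connected. By (\ref{lift}) its action lifts to the $\mu$-torsor $Z$. If $s\ge|\varpi|$, this gives a second action of $K_1$ on $Z$. The two actions commute with $\mu$ and agree on $Z/\mu$. They therefore differ by a homomorphism $K_1\to\mu$, which is trivial because $K_1$ is pro-$p$. Since $n>r$, we can choose $s$ with $|\varpi|^n<s|\varpi|^r$. Now apply (\ref{lift}) to $Z$ with $A=\F_p$.

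(ii) Let $Z_1$ be the image of $Z$ in $Y'_1$. It is connected by (c). The edge affinoid of $\Omega$ is preserved by $\GG_s$ for $s<|\varpi|$. As in (i), this group acts on $Z_1$ compatibly with $K_2$. For $|\varpi|^{n+1}\le s<|\varpi|^{1+r}$ the action lifts to $Z$. The two resulting actions of $K_{n+1}$ on $Z$ differ by a homomorphism to $\F_{q^2}$. This homomorphism kills $p$-th powers, hence $K_{2n+1}$. As $2n+1>1+2r$, a last application of (\ref{lift}) concludes.
\end{proof}

\begin{lem}\label{inj}
(i) Let $Z'$ be a piece of $Y'_1$, and let $Z^+,Z^-$ be its parts above the two vertices. Then $H^1(Z',\F_p)\to H^1(Z^+,\F_p)\oplus H^1(Z^-,\F_p)$ is injective.

(ii) For $m\in\{1,2\}$, the pieces of $Y_m$ and of $Y'_m$ are connected.
\end{lem}

\begin{proof}
(i) We use Berkovich spaces. The complement of $Z^+\cup Z^-$ in $Z'$ is an open annulus $\mathcal A$. A torsor which is trivial on $Z^\pm$ is trivial on a neighbourhood of $Z^\pm$, hence on the union of $Z^\pm$ with a subannulus at the corresponding end of $\mathcal A$. Glue a disc to each end of $\mathcal A$ and extend the torsor trivially. We get a finite \'etale covering of $\PP_C$, which is trivial. So the torsor is trivial on $\mathcal A$ too. The two overlaps are connected and disjoint, so the three trivialisations can be adjusted to agree.

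(ii) A Galois covering of a connected space is connected as soon as it is connected above some nonempty open subset. By (c), it remains to treat $Y_2$. The stabiliser $A\subset\Delta_1/\Delta_2$ of a connected component of a piece of $Y_2$ is stable under conjugation by $\cO_\Delta^\times$. Indeed, by (b), each element of $\cO_\Delta^\times$ preserves the piece after multiplication by a suitable element of $K$. Conjugation acts on $\F_{q^2}$ through all the $(q+1)$-th roots of unity, and these generate the field $\F_{q^2}$ over $\F_p$. Hence $A=0$ or $A=\F_{q^2}$.

Suppose $A=0$. By the action of $G\times\Delta^\times$, the covering $\Sigma_2\to\Sigma_1$ splits above every vertex. By (i) it splits above every closed edge, and so above the whole tree. This contradicts the connectedness of $\Sigma_2$.
\end{proof}

\subsection{From diagrams to Galois representations}\label{diag}

We compute $V_m(\pi)$ from a diagram. Put $n_1=n$ and $n_2=2n+1$. The case $m=1$ of the next result contains Theorem \ref{T1}.

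\begin{thm}\label{localthm}
Let $\pi$ be a smooth representation of $G$ over $k_E$, and let $m\in\{1,2\}$.

(i) Restriction identifies $V_m(\pi)$ with the space of $\xi\in H^1(Y'_m,\pi(1))^\cu$ which are fixed by $I$ and $\Pi$ and whose restriction to $Y_m$ is fixed by $KL^\times$. In particular $V_m$ is left exact, and $V_1=V$.

(ii) An isomorphism $D_{n_m}(\pi)\cong D_{n_m}(\pi')$ induces a $W_L$-equivariant isomorphism $V_m(\pi)\cong V_m(\pi')$.
\end{thm}

\begin{proof}
(i) The group $\mu$ preserves each piece, and the pieces are connected. So $(H^0)^\cu$ vanishes on $Y_m$, on $Y'_m$, on their translates, and on their products with locally profinite sets.

Cover $\cM_m$ by the translates of $Y'_m$, indexed by the edges of the tree. Nonempty intersections of distinct translates are translates of $Y_m$. The \v Cech spectral sequence identifies $H^1(\cM_m,\pi(1))^\cu$ with the families of classes above the closed edges which agree above the vertices. It also shows that a class in $H^1(G\times\cM_m,\pi(1))^\cu$ is determined by its restrictions to the $\{g\}\times\cM_m$. The spectral sequence of the covering $\cM_m\to[\cM_m/G]$ then gives
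\begin{equation}\label{inv}
V_m(\pi)=\big(H^1(\cM_m,\pi(1))^\cu\big)^G .
\end{equation}
Now $G$ is transitive on oriented edges. The stabiliser of the standard vertex is $KL^\times$, and that of the standard edge is generated by $I$ and $\Pi$. This gives the stated description.

For a piece $Z$ we have $H^1(Z,\pi(1))=H^1(Z,\mu_p)\otimes_{\F_p}\pi$ by quasi-compactness, whence left exactness. If $m=1$, Lemma \ref{inj}(i) shows that an extension of $(\xi,\Pi\xi)$ to $Y'$ is unique. It is therefore fixed by $I$ and $\Pi$, and $V_1=V$.

(ii) Put $N=\pi^{K_{n_m}}$ and $\widetilde N=N+\Pi N$. Let $\xi$ be as in (i). We claim that $\xi$ has coefficients in $\widetilde N$ and that $\xi|_{Y_m}$ has coefficients in $N$.

For $m=2$ this follows from Proposition \ref{trivial}(ii), since $K_{n_2}\subset I$ fixes $\xi$. For $m=1$, Proposition \ref{trivial}(i) shows that $\xi|_Y$ has coefficients in $N$. Then $\xi|_{\Pi Y}$ has coefficients in $\Pi N$. The image of $\xi$ in $H^1(Y',(\pi/\widetilde N)(1))$ thus vanishes at both vertices, so it vanishes by Lemma \ref{inj}(i).

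Let $\iota:N\to N'$ be an isomorphism of diagrams. The formula $u+\Pi u'\mapsto\iota(u)+\Pi\iota(u')$ is well defined, because $\iota$ commutes with $\Pi$ on $N\cap\Pi N$. It gives an isomorphism $\widetilde N\to\widetilde N'$ commuting with $I$ and $\Pi$. Applying it to coefficients gives the required isomorphism.
\end{proof}

\begin{lem}\label{sl2}
Let $N$ be a smooth $\Z/p^2[G]$-module with a finite filtration whose graded pieces are isomorphic to $\pi$. If $H^1([\PP/\Delta^1_m],\cF_N)^\cu\ne0$, then $V_m(\pi)\ne0$.
\end{lem}

\begin{proof}
We have $[\PP/\Delta_m^1]=[\Sigma_m/\SL_2(L)]$. As for (\ref{inv}), the group in question is $(H^1(\Sigma_m,N)^\cu)^{\SL_2(L)}$. This is left exact in $N$ since $(H^0)^\cu=0$, so it is nonzero for $N=\pi$.

As $\SL_2(L)$ is transitive on edges, the latter space embeds in $H^1(Z',\F_p)\otimes\pi$ for one piece $Z'$ of $Y'_m$. It is therefore a smooth representation of the pro-$p$ group $G^1/\SL_2(L)$, and it has nonzero invariants. By (\ref{inv}), these invariants are $V_m(\pi)$ up to a Tate twist.
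\end{proof}

\subsection{The Steinberg representation and Kummer classes}\label{stein}

We relate the system (\ref{system}) to the cohomology of $\Omega$.

Let $B=\{(a:b),\ |a|>|b|\}\subset\PP(L)$. The map $\phi\mapsto\phi(1_B)$ identifies $\Hom_G(\St,\pi)$ with the space of $w_0\in\pi^{IL^\times}$ such that
\begin{equation}\label{harm}
\Pi w_0=-w_0,\qquad \sum_{g\in K/I}gw_0=0 .
\end{equation}
This is the usual description of $\St$ by oriented edges. Let $\partial\tau\in H^1(G,\St)$ be the class of $g\mapsto gf_\tau-f_\tau$.

\begin{lem}\label{visible}
The system (\ref{system}) has a solution in $\pi^{K_n}$ if and only if $\phi_*\partial\tau=0$ in $H^1(G,\pi)$. This condition depends only on $\tau$, on $D_n(\pi)$ and on $w_0=\phi(1_B)$.
\end{lem}

\begin{proof}
Since $\tau$ kills $1+\gp^n$, the function $f_\tau$ is fixed by $K_n$ and by $\Pi K_n\Pi^{-1}$. So every solution of (\ref{system}) in $\pi$ satisfies the same identity for all $g\in G$, and lies in $\pi^{K_n}\cap\Pi\pi^{K_n}$. This proves the first assertion.

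The functions $gf_\tau-f_\tau$ in (\ref{system}) factor through $\PP(\cO_L/\gp^n)$. Call the fibres of $\PP(L)\to\PP(\cO_L/\gp^j)$ balls of level $j$. Those of level $1$ are the $gB$ with $g\in K$. For $2\le j\le n$, those of level $j$ have the form $g\Pi B'$ with $g\in K$ and $B'$ of level $j-1$. By induction on $j$, the right side of (\ref{system}) is computed from $w_0$ inside $D_n(\pi)$.
\end{proof}

Put $\cQ(\pi)=H^1([\Omega/G],\pi(1))$. Fix an isomorphism $\mu_p(C)\cong\F_p$. For $\sigma\in W_L$ with $\omega(\sigma)=1$, put $\tau_\sigma(a)=\sigma(a^{1/p})/a^{1/p}$. The $\tau_\sigma$ span $\Hom(L^\times,k_E)$, because $[L(\mu_p):L]$ is prime to $p$.

\begin{prop}\label{kummer}
There is a functorial $W_L$-equivariant exact sequence
$$0\to H^1(G,\pi)(1)\to\cQ(\pi)\to\Hom_G(\St,\pi)\to H^2(G,\pi)(1).$$
If $\xi\in\cQ(\pi)$ has image $\phi$ and $\omega(\sigma)=1$, then $\sigma\xi-\xi=\pm\phi_*\partial\tau_\sigma$, with a universal sign.
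\end{prop}

\begin{proof}
Choose a continuous section $a\mapsto\ell_a$ of $L^2\setminus\{0\}\to\PP(L)$. View $\ell_a$ as the function $z\mapsto\det(\ell_a,(z,1))$ on $\Omega$. Let $\cT_0$ be the \'etale sheaf of continuous families $(y_a)_a$ of units, up to a common factor, such that $y_a^p/\ell_a$ is independent of $a$. It is a torsor under the $\F_p$-form of $\St(1)$, and it is defined over $L$.

The map $\phi\mapsto\phi_*\cT_0$ is a bijection $\Hom(\St,\pi)\to H^1(\Omega,\pi(1))$. This is Drinfeld's computation \cite{Dr}; we recall why it allows infinite coefficients. Exhaust $\Omega$ by the standard affinoids $\Omega_j$, whose Picard groups vanish. For $j'\gg j$, a unit on $\Omega_{j'}$ becomes on $\Omega_j$ a product of functions $\ell_a/\ell_b$ and of a $p$-th power. So the pro-system $H^1(\Omega_j,\mu_p)$ is isomorphic to the system of finite quotients of the dual of the $\F_p$-form of $\St$. The exact sequence is now the Hochschild--Serre sequence.

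Write $g\ell_{g^{-1}a}=j(g,a)\ell_a$ with $j(g,a)\in L^\times$. A continuous choice of $p$-th roots of $j(g,\cdot)$ gives an isomorphism $\alpha_g:g_*\cT_0\to\cT_0$ over $C$. The class $\xi$ is represented by the torsor $\phi_*\cT_0$ with an equivariant structure of the form $\phi_*\alpha_g+b_g$, where $b_g\in\pi(1)$. The element $\sigma$ fixes $\cT_0$ and $b_g$, and changes $\alpha_g$ by $\pm\tau_\sigma\circ j(g,\cdot)$.

Finally, $g\mapsto\tau\circ j(g,\cdot)$ is, up to sign, the coboundary of the function $f$ defined by $f(\lambda\ell_a)=\tau(\lambda)$. As $f-f_\tau$ descends to $\PP(L)$, this cocycle represents $\pm\partial\tau$.
\end{proof}

\section{Global results}\label{global}

\subsection{Some preliminaries}\label{gprel}

We fix the global data and state the two geometric theorems that we quote.

Let $D\ne{\rm M}_2(\Q)$ be a quaternion algebra over $F$, split at $v$ and at exactly one infinite place. Let $X_U$ be the associated Shimura curves, normalised as in \cite[\S3.1]{BD}. Fix a compact open subgroup $U^v=\prod_{w\ne v}U_w$ away from $v$. We take it small enough that the arithmetic groups uniformising $X_{KU^v}$ are torsion free modulo the centre. Let $\rb:\gF\to\GL_2(k_E)$ be continuous and absolutely irreducible, and assume that
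$$\pi=\Hom_{\gF}\Big(\rb,\ \varinjlim_{U_v}H^1(X_{U_vU^v,\overline\Q},k_E)(1)\Big)\ne0 .$$

Let $\gm$ be the maximal ideal attached to $\rb$ in the Hecke algebra of the good places not dividing $p$. Let $H$ be the localisation at $\gm$ of the direct limit above. It is an admissible representation of $G$, and each of its elements is killed by a power of $\gm$. The cohomology in degrees $0$ and $2$ vanishes after localisation at $\gm$.

We use the theorem of Boston, Lenstra and Ribet \cite{BLR}: a smooth $k_E[\gF]$-module on which every $\sigma$ is killed by the characteristic polynomial of $\rb(\sigma)$ is a direct sum of copies of $\rb$. With the congruence relation it gives $H[\gm]=\rb\otimes\pi$ (see \cite[\S4]{BDJ}).

Put $\cX=\varprojlim_{U_v}X_{U_vU^v,L}^\diamondsuit$. Dividing by Frobenius, $\cX$ descends to $\Div$. We write $\cX_x$ for its fibre at a divisor $x$.

\begin{thm}[{\cite[\S1.2]{DHKZ}, in the sense of \cite[Def.~5.4]{Ki}}]\label{igusa}
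There is a v-stack $\mathcal I$, with an action of the ad\`elic group away from $v$ and an invariant map $y\mapsto\cE_y$ to the stack of rank two bundles on the Fargues--Fontaine curve of $L$, such that $\cX_x$ is the quotient by $U^v$ of the sheaf of pairs $(y\in\mathcal I,\ \cE_y\subset_x\cO^2)$. This identification holds over $\Div$ and is compatible with all Hecke actions.
\end{thm}

This is the fibre product formula of \emph{loc.\ cit.} for the Shimura datum of abelian type attached to $D$. We have trivialised the bundles at the other places above $p$, where there is no modification. Compatibility with the descent to $\Div$ is the Frobenius axiom of \cite{Ki}.

With the opposite sign convention the inclusion reads $\cO^2\subset_x\cE_y$. One then dualises all bundles, also in the definition of $\cM$. Up to conjugation, this composes the action of $G$ on $\cM$ with $g\mapsto g/\det g$, which changes nothing in Section \ref{local}. We normalise $\cM$, and hence $V$, accordingly.

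Let $D'$ be the totally definite algebra obtained from $D$ by changing the invariants at $v$ and at the split infinite place. Let
$$T=\varprojlim_m\ D'^\times\backslash (D'\otimes\mathbb A_f)^\times/\Delta_mU^v .$$
This is a profinite set with an action of $\Delta^\times$.

\begin{thm}[\cite{Ca1}, \cite{Ca2}]\label{carayol}
The supersingular locus of $\cX_C$ is an open subspace $\cX^{\rm ss}\cong(\cM\times T)/\Delta^\times$. The isomorphism is compatible with $\SL_2(L)$ and with the Hecke correspondences away from $v$.
\end{thm}

We only use the action of $\SL_2(L)$ here, so the sign convention plays no role.

\subsection{Exchanging two divisors}\label{exch}

We show that the local action of $W_L$ on $\cH_m(H)$ is isomorphic to the action which comes from the global Galois action on $H$.

Let $S\subset\Spd C\times_{\overline\F_q}\Spd C$ be the open subspace on which the two divisors $x_1,x_2$ are distinct. The group $W_L\times W_L$ acts on $S$.

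\begin{lem}\label{conn}
The space $S$ is connected.
\end{lem}

\begin{proof}
The tilt of the completion of $L^{\rm ab}$ is the completed perfection of $\overline\F_q((t))$. So $\Spd C\times\Spd C$ is a pro-finite \'etale Galois covering of the perfectoid punctured open unit disc over $C^\flat$ with coordinate $t$. In this disc the locus $x_1=x_2$ is one $L^\times$-orbit, which is a closed set of classical points \cite[\S II.2]{FS}. Its complement $S_0$ is connected, because classical points are leaves of the Berkovich disc.

A finite separable extension of $\overline\F_q((t))$ has the form $\overline\F_q((u))$. The corresponding covering is the punctured disc with coordinate $u$, and it has a single point above the Gauss point of a circle $|t|=s$. Hence $S\to S_0$ has a fibre reduced to one point. This map is open and closed. So every nonempty open and closed subset of $S$ maps onto $S_0$, and contains that point.
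\end{proof}

\begin{prop}\label{typic}
For $m\in\{1,2\}$ there is a finite-dimensional representation $M_m$ of $\Delta^\times$ such that $\cH_m(H)[\gm]\cong\rb_v\otimes M_m$ as representations of $W_L\times\Delta^\times$.
\end{prop}

\begin{proof}
Let $\cZ\to S$ be the quotient by $U^v$ of the sheaf of pairs consisting of $y\in\mathcal I$ and of an injection $\cE_y\to\cO(1/2)$ whose cokernel is a line bundle on $x_1\sqcup x_2$. Such an injection factors uniquely as
$$\cE_y\subset_{x_2}\cE'\subset_{x_1}\cO(1/2).$$
At each geometric point, $\cE'$ has degree $0$ and slopes at most $1/2$, so it is trivial. Its trivialisations form a $G$-torsor. By Theorem \ref{igusa}, and by symmetry,
\begin{equation}\label{two}
(\cM_{x_1}\times_S\cX_{x_2})/G\ \cong\ \cZ\ \cong\ (\cM_{x_2}\times_S\cX_{x_1})/G .
\end{equation}
These isomorphisms commute with $W_L\times W_L$, with $\Delta^\times$ and with the Hecke correspondences.

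Using the first one, factor $[\cZ/\Delta_m]\to S$ as
$$[\cZ/\Delta_m]\xrightarrow{\ a\ }[\PP_{x_1}/\Delta_m]\xrightarrow{\ b\ }S .$$
After pullback to $\cM_{x_1}$, the map $a$ is a base change of $\cX_C$. The mod $p$ cohomology of a proper algebraic curve agrees with that of its analytification over any geometric point \cite[Thm.~3.7.2]{Hub}. Hence, ignoring Tate twists, $(R^ja_*k_E)_\gm$ is $\cF_H$ for $j=1$ and zero otherwise.

The stalks of the \'etale sheaf $R^1b_*\cF_H$ on $S$ are the cohomology groups of the geometric fibres of $b$. By Theorem \ref{scholze} and Hochschild--Serre, the natural map from the constant sheaf $\cH_m(H)$ to this sheaf is an isomorphism on stalks.

Twist once by the cyclotomic character of each factor. We find that $(R^2(ba)_*k_E)_\gm$ becomes the constant sheaf with value $\cH_m(H)$. On it, the first copy of $W_L$ acts by the local action. The second acts by restriction of the action of $\gF$ induced by functoriality from $H$.

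The second isomorphism in (\ref{two}) gives the same description with the two copies interchanged. Take global sections and use Lemma \ref{conn}. We get an automorphism of $\cH_m(H)$ which commutes with $\Delta^\times$ and with the Hecke operators, and which carries the local action to the global one.

The congruence relation holds on $H$, hence on $\cH_m(H)$. The action of $\gF$ on $\cH_m(H)$ is smooth, because $\cH_m$ commutes with filtered colimits. By Chebotarev's theorem and \cite{BLR}, the global action on $\cH_m(H)[\gm]$ is $\rb\otimes M_m$, with $M_m=\Hom_{\gF}(\rb,\cH_m(H)[\gm])$. The proposition follows.
\end{proof}

\subsection{Supersingular cycles}\label{cyc}

We produce nonzero elements of $V_m(\pi)$ from automorphic forms on $D'$.

Put $\Lambda=\cO_E/p^2$. For a profinite set $T'$, write $\Lambda(T')$ f  or the $\Lambda$-module of locally constant functions on $T'$.

\begin{lem}\label{JL}
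One has $\Lambda(T/\Delta_2)^\cu_\gm\ne0$. If $\pi$ is not of Steinberg type, then also $\Lambda(T/\Delta_1)^\cu_\gm\ne0$.
\end{lem}

\begin{proof}
Let $\sigma\subset\pi$ be an irreducible $K$-subrepresentation. Let $\vartheta$ be a supercuspidal $K$-type with tame central character whose reduction has $\sigma$ as a constituent. Then $\rb$ l ifts to a weight two automorphic representation of $D^\times$ which has $U^v$-fixed vectors and contains $\vartheta$. This is the usual consequence of the exactness of $H^1(X_{KU^v},-)_\gm$ in the coefficients; see \cite[Prop.~2.10]{BDJ} and \cite[Lem.~3.2.1]{BD}. We transfer this representation to $D'^\times$ by the Jacquet--Langlands correspondence.

If $\dim\sigma<q$, we can take for $\vartheta$ the cuspidal representation of $\GL_2(\F_q)$ attached to a character $\chi\ne\chi^q$ of $\F_{q^2}^\times$ \cite[Lem.~4.1]{BD}. The corresponding representation of $\Delta^\times$ is trivial on $\Delta_1$. It contains $\chi$, which is nontrivial on $\mu$.

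For any $\sigma$ we can take $\vartheta$ of conductor $3$ \cite[Lem.~4.1, Prop.~4.4]{BD}. The corresponding representation of $\Delta^\times$ is trivial on $\Delta_2$. It contains all $q+1$ characters of $\F_{q^2}^\times$ with a given restriction to $\F_q^\times$ \cite[Prop.~4.7]{BD}. At most two of these are trivial on $\mu$.

In each case we obtain a nonzero space in characteristic $0$, hence a nonzero module over $\Lambda$.
\end{proof}

\begin{prop}\label{nonzero}
One has $V_2(\pi)\ne0$. If $\pi$ is not of Steinberg type, then $V_1(\pi)\ne0$.
\end{prop}

\begin{proof}
Let $m$ be such that $\Lambda(T/\Delta_m)^\cu_\gm\ne0$, and put $J=\Delta^1_m$. We work over $C$, ignore Tate twists, and consider
$$\cZ_0=(\cM^0\times\cX_C)/\SL_2(L)\longrightarrow\PP .$$
Let $H_\Lambda$ be the analogue of $H$ with coefficients in $\Lambda$. It has a finite filtration with graded pieces $H$. The Leray spectral sequence gives, as in \S\ref{exch},
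\begin{equation}\label{leray}
H^2([\cZ_0/J],\Lambda)_\gm=H^1([\PP/J],\cF_{H_\Lambda}).
\end{equation}

By Theorem \ref{carayol}, the open subspace $\cZ^{\rm ss}_0=(\cM^0\times\cX^{\rm ss})/\SL_2(L)$ maps to $[(\Omega\times\Omega)/\SL_2(L)]$. The inverse image of the diagonal is
$$(\cM^0\times T)/\SL_2(L)=\PP\times T .$$
It is proper over $\PP$, hence closed in $\cZ_0$. Restriction to it, followed by the degree, is a map
$$\mathrm{res}:H^2([\cZ_0/J],\Lambda)\longrightarrow\Lambda(T/J)$$
which commutes with $\mu$ and with the Hecke operators.

We claim that its image contains $2\Lambda(T/J)$. Let $\mathcal N$ be the pullback to $\cZ_0^{\rm ss}$ of the line bundle of the diagonal divisor. It is trivialised outside $\PP\times T$. On $\PP\times T$ it is the pullback of the tangent bundle $\cO_\Omega(2)$, which is $\cO_{\PP}(-2)$ by (a).

Let $T'\subset T$ be open, closed and $J$-stable. Glue $\mathcal N$ on $\cZ_0^{\rm ss}\setminus(\PP\times(T\setminus T'))$ to the trivial bundle on $\cZ_0\setminus(\PP\times T')$. This gives a $J$-equivariant line bundle on $\cZ_0$ for the v-topology. Its Chern class, defined by the Kummer sequence, is sent by $\mathrm{res}$ to $-2\cdot1_{T'}$. This proves the claim.

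The module $\Lambda(T/J)^\cu_\gm$ is nonzero and flat over $\Lambda$. Moreover $2\ne0$ in $\Lambda$, even if $p=2$. So the $\cu$-part of (\ref{leray}) is nonzero, and $V_m(H)\ne0$ by Lemma \ref{sl2}.

An element of $V_m(H)$ is determined by its restriction to one piece of $Y'_m$, so it is killed by a power of $\gm$. Therefore $V_m(H)[\gm]\ne0$. By left exactness this space is $V_m(H[\gm])=V_m(\pi)^{\oplus2}$.
\end{proof}

\subsection{Main results}\label{main}

We prove Theorems \ref{T2} and \ref{T3}.

\begin{proof}[Proof of Theorem \ref{T2}(i)]
For $m\in\{1,2\}$, Theorem \ref{localthm}(i) and Proposition \ref{typic} give isomorphisms of finite-dimensional $W_L$-representations
\begin{equation}\label{values}
V_m(\pi)^{\oplus2}=V_m(H[\gm])=\cH_m(H)[\gm]^\cu\cong\rb_v\otimes M_m^\cu .
\end{equation}
Comparing dimensions gives $\dim M_m^\cu=\dim V_m(\pi)$. Non-vanishing is Proposition \ref{nonzero}.
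\end{proof}

Suppose now that $\pi$ is of Steinberg type. The irreducible representations of $\GL_2(\F_q)$ of dimension $q$ are the twists of its Steinberg representation, and they are injective. So $\pi^{K_1}$ is a direct sum of such twists. Choose a common eigenvector $w_0$ of $I$ and $\Pi$. There is a character $\eta$ of $L^\times$ such that $w_0$ is fixed by $IL^\times$ and satisfies (\ref{harm}) in $\pi\otimes\eta^{-1}\circ\det$.

Replace $\pi$ and $H$ by their twists by $\eta^{-1}\circ\det$. By (b), this twists $\cH_1(H)$ by a character of $\Delta^\times\times W_L$, whose restriction to $W_L$ corresponds to $\eta^{\pm1}$, with a universal sign. We twist $\rb_v$ by the same character, so that Proposition \ref{typic} still holds. This is the twist meant in Theorem \ref{T2}(ii).

We have $\pi^K=0$, hence $H^K=0$, and likewise $H^{G^1}=0$. Inflation and restriction then give $\cQ(H)=\cH_1(H)^{\Delta^\times}$. Put
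$$Q=\cQ(H)[\gm],\qquad P^0=\Hom_G(\St,H[\gm])\ne0,\qquad P^1=H^1(G,H)[\gm].$$
By Propositions \ref{kummer} and \ref{typic} we have an exact sequence and an isomorphism
\begin{equation}\label{seq}
0\to P^1(1)\to Q\to P^0,\qquad Q\cong\rb_v\otimes M,
\end{equation}
with $M$ of finite dimension and with trivial action of $W_L$ on $P^0$, $P^1$ and $M$.

The map $P^0\to P^1$ given by $\phi\mapsto\phi_*\partial(\val)$ is injective. Indeed, $f_{\val}$ is fixed by $K$, and $\Pi f_{\val}-f_{\val}=\pm1_B$ in $\St$. A solution $w\in H$ of (\ref{system}) for $\tau=\val$ therefore lies in $H^K=0$, and then $\phi(1_B)=0$. In particular $P^1\ne0$, so $\rb_v$ contains $\omega$.

\begin{proof}[Proof of Theorem \ref{T2}(ii)]
As $\rb_v$ is not scalar, its $\omega$-eigenspace is a line, so $\dim P^1\le\dim M$. Then
$$\dim M\ \le\ \dim Q-\dim P^1\ \le\ \dim P^0\ \le\ \dim P^1\ \le\ \dim M .$$
These are all equalities. So $Q\to P^0$ is surjective, and $\rb_v$ is an extension of $1$ by $\omega$.

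Let $c\in H^1(L,k_E(1))=L^\times\otimes k_E$ be its class. In a suitable basis, $\sigma e_2=e_2+\tau_\sigma(c)e_1$ whenever $\omega(\sigma)=1$. Any nonzero $\phi\in P^0$ is the image of some $e_2\otimes u$ with $u\ne0$ in $M$. Proposition \ref{kummer} gives
$$\phi_*\partial\tau=\pm\,\tau(c)\,e_1\otimes u\qquad\text{in }H^1(G,H),$$
first for $\tau=\tau_\sigma$, then for all $\tau$ by linearity. Taking $\tau=\val$ shows that $\val(c)\ne0$.

It remains to pass from $H$ to $\pi$. Identify $\pi$ with a direct summand of $H[\gm]$, and let $\phi$ take values in $\pi$. If $w\in H$ solves (\ref{system}) and $t\in\gm$, then $tw\in H^G=0$. So $w\in H[\gm]$, and its projection to $\pi$ is a solution. Lemma \ref{visible} completes the proof.
\end{proof}

The Taylor--Wiles hypothesis of \cite{BD} is the following: $p>2$, the restriction of $\rb$ to $F(\mu_p)$ is absolutely irreducible, and if $p=5$ its projective image is not ${\rm PSL}_2(\F_5)$.

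\begin{lem}\label{nondeg}
The pair $(\pi,\rb_v)$ is not degenerate if $\mu_p\not\subset L$, or if $\rb$ satisfies the Taylor--Wiles hypothesis.
\end{lem}

\begin{proof}
Let $\pi$ be of Steinberg type. If $\mu_p\not\subset L$, then $\omega\ne1$, and the last map in Proposition \ref{kummer} vanishes by equivariance. Applying this to $H[\gm]$ shows that $Q\to P^0$ is surjective in (\ref{seq}). So the twisted $\rb_v$ has the two distinct constituents $\omega$ and $1$.

Under the Taylor--Wiles hypothesis, \cite[Thm.~3.2.2]{BD} provides weight two modular lifts with the same inertial types as prescribed local lifts, provided the determinants are compatible. Away from $v$, take the local lifts given by an automorphic representation of $D^\times$ of level $U^v$ which lifts $\rb$. If $\rb_v$ is scalar, take at $v$ a finite order twist of $\varepsilon\oplus1$; its determinant can be adjusted because $p$ is odd. We get an automorphic representation of level $U^v$ whose component at $v$ is a twist of an unramified one. Reducing modulo $p$ shows that $\pi$ contains a character of $K$. So $\pi$ is not of Steinberg type.
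\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Suppose that $D_{n_m}(\pi)^{\oplus a}\cong D_{n_m}(\pi')^{\oplus a'}$ and $V_m(\pi)\ne0$. By Theorem \ref{localthm}(ii) and (\ref{values}), there is $N\ge1$ with $\rb_v^{\,\oplus N}\cong(\rb'_{v'})^{\oplus N}$. The Krull--Schmidt theorem gives $\rb_v\cong\rb'_{v'}$. By Proposition \ref{nonzero}, this settles the level $2n+1$ in all cases, and the level $n$ when $\pi$ is not of Steinberg type.

Otherwise $\pi$ and $\pi'$ are both of Steinberg type, and neither local representation is scalar. The isomorphism of diagrams carries $w_0$ to a vector with the same character $\eta$. So the same twist applies to both sides, and we get corresponding nonzero maps $\St\to\pi^{\oplus a}$ and $\St\to\pi'^{\oplus a'}$. By Lemma \ref{visible}, the two systems (\ref{system}) are solvable for the same $\tau$. By Theorem \ref{T2}(ii), applied to each component, the nonzero classes $c$ and $c'$ are killed by the same linear forms. They are thus proportional, and $\rb_v\cong\rb'_{v'}$.
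\end{proof}

\subsection{Lower bounds for the level}\label{lower}

We prove Theorem \ref{T4} with tr\`es ramifi\'ees extensions.

Let $p$ be odd. For $c\in L^\times$ with $p\nmid\val(c)$, let $\rb_c$ be the corresponding extension of $1$ by $\omega$. One has $\rb_c\cong\rb_{c'}$ if and only if $c$ and $c'$ span the same line in $L^\times\otimes k_E$.

By \cite[Cor.~A.3]{GK} and a global twist, there are a totally real field $F$, a place $v$ with $F_v\cong L$, and a modular $\rb$ satisfying the Taylor--Wiles hypothesis with $\rb_v\cong\rb_c$. Choose $D$ so that its finite ramified places are good places at which Frobenius acts through $\rb\oplus\omega$ as a complex conjugation. By \cite[Cor.~3.2.3]{BD}, we then have $\pi\ne0$ for $U^v$ small enough.

\begin{proof}[Proof of Theorem \ref{T4}]
(i) Let $L$ be unramified. The only Serre weight of $\rb_c$ is the Steinberg weight \cite{BDJ}, so $\pi$ is of Steinberg type by the theorem of Gee and Kisin \cite[Thm.~3.1.1]{BD}. The operator $\Pi^2$ acts through the central character of $\pi$. As $p$ is odd, the pro-$p$ Iwahori invariants have a basis of eigenvectors for $I$ and $\Pi$.

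By \S\ref{main}, the character $\eta$ attached to such an eigenvector is determined by the unique one-dimensional quotient of $\rb_v$. Hence $D_1(\pi)$ is a direct sum of copies of a diagram which does not depend on $c$. But $\rb_p\not\cong\rb_{p(1+p)}$.

(ii) Let $L'$ be a tamely ramified finite extension of $\Q_p$ which contains a primitive $p$-th root of unity $\zeta$. Let $L=L'(\varpi)$, where $\varpi^p$ is a uniformiser of $L'$. Let $\gamma$ be the automorphism of $L/L'$ with $\gamma(\varpi)=\zeta\varpi$, and put $j=e/(p-1)$.

Since $\zeta\in1+\gp^j$, we have $\gamma(g)\in gK_j$ for all $g\in KL^\times\cup\{\Pi\}$. So the identity is an isomorphism $D_j(\pi)\cong D_j(\pi\circ\gamma)$.

Take $c=\varpi$. The representation $\pi\circ\gamma$ comes from the same global data, with the identification $F_v\cong L$ composed with $\gamma^{\pm1}$. Its local Galois representation is therefore $\rb_{\zeta^{\pm1}\varpi}$. By Kummer theory $\zeta\notin L^{\times p}$, because $\zeta$ is a unit of $L'$ which is not a $p$-th power in $L'$. Hence $\rb_{\zeta^{\pm1}\varpi}\not\cong\rb_\varpi$.
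\end{proof}

\end{document}
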